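\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}

\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathrm{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}

\title{Beyond matroids and auctions:\\ a prophet inequality for subadditive buyers with matroid constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the online allocation of many items to buyers with combinatorial valuations, where each item can be shared by any set of buyers that is independent in that item's own matroid. For subadditive buyers and arbitrary matroids we prove a prophet inequality with ratio $200$. Up to the constant, it contains both the matroid prophet inequality of Kleinberg and Weinberg (one item) and the subadditive prophet inequality of Correa and Cristi (rank one). The main tool is an online reduction from an arbitrary matroid to a partition matroid.

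We also determine how far subadditivity can be relaxed. A class of valuations that is closed under bundling and deleting items admits a constant ratio if and only if it does not contain arbitrarily large, nearly single-minded valuations. For ordinary combinatorial auctions, the same condition characterizes constant ratios in the prophet, single-sample, and secretary models.
\end{abstract}

\section{Introduction}

In prophet inequalities and secretary problems, buyers arrive one by one, each must be served or turned away on the spot, and the resulting welfare is compared with the offline optimum. In a prophet inequality the buyers' values come from known independent distributions. In a secretary problem they are arbitrary, but the order is random.

The price of allowing arbitrary downward-closed constraints is now understood. Babaioff, Immorlica, and Kleinberg \cite{BIK07} showed that no constant ratio is possible, and Rubinstein \cite{Rub16} gave polylogarithmic algorithms. After the work of Rubinstein and Singla \cite{RS26} and Zhang \cite{Zha26}, the tight ratios are $\Theta(\log^2 n/\log\log n)$ for the prophet and $\Theta(\log n)$ for the secretary. What remains is to understand which structure makes a \emph{constant} ratio possible.

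Two broad answers are known. The first restricts the feasible sets. If the buyers who are served must be independent in a matroid, there is a $2$-competitive prophet inequality \cite{KW12} and a constant-competitive secretary algorithm \cite{Sin26}. The second restricts the valuations. In a combinatorial auction each of $m$ items goes to at most one buyer, and constant ratios are known for fractionally subadditive (XOS) buyers \cite{KRTV13,FGL15,DKLRS24}. For subadditive buyers, D\"utting, Kesselheim, and Lucier \cite{DKL20} obtained a prophet inequality with ratio $O(\log\log m)$, and Correa and Cristi \cite{CC23} obtained ratio $6$. Their result has since been made efficient \cite{MNPSSS26} and improved to $4$ \cite{Eff26}, and a constant ratio is possible from a single sample \cite{CD26}.

These two answers do not combine in a black-box way. Suppose that every item has its own matroid. Running a contention resolution scheme \cite{FSZ16} on each item gives a buyer every item she requests with constant probability. This suffices for XOS buyers, and hence gives $O(\log m)$ for subadditive buyers \cite{BR11}. But a random set that contains each item with probability $1/2$ may carry only an $O(1/\log m)$-fraction of the value of a subadditive buyer.\footnote{For the standard example, let the items be the nonzero vectors of $\mathbb{F}_2^k$, and let the value of a set be the least number of hyperplanes $\{z: a\cdot z=1\}$ that cover it. The set of all items is worth $k$, while a random such hyperplane is worth $1$.} One must therefore control the joint behavior of $m$ unrelated matroids that are all fed by the same buyers.

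\subsubsection*{Our results}

We show that the two kinds of structure can be combined. In {\sc Matroid-Supply Prophet}, the set of buyers who receive item $j$ must be independent in an arbitrary matroid $\M_j$.

\begin{thm*}[Main Theorem]
There is a $200$-competitive algorithm for {\sc Matroid-Supply Prophet} with subadditive buyers.
\end{thm*}

To our knowledge, no constant ratio was known for this problem. The proof needs less than subadditivity. Throughout, a \emph{valuation} is a monotone set function $v$ with $v(\emptyset)=0$.

\begin{defn}
Let $d\ge1$. A valuation $v$ is \emph{$d$-subadditive} if for every set $A$ and all pairwise disjoint sets $T_0,\dots,T_d$,
\begin{equation}\label{eq:dsub}
v(A)\le\sum_{l=0}^{d}v(A\setminus T_l).
\end{equation}
\end{defn}

The case $d=1$ is exactly subadditivity. Condition \eqref{eq:dsub} is preserved by sums and maxima, and it holds for a single-minded buyer who wants at most $d$ items. It therefore also covers the class MPH-$d$ of valuations with limited complements \cite{FFIILS15}. For $d$-subadditive buyers our ratio is $O(d^4)$. For ordinary auctions we also obtain $O(d^4)$ in the secretary model, and from a single sample.

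This condition turns out to be the exact boundary. Call a class of valuations \emph{minor-closed} if it is closed under scaling and under renaming, deleting, and bundling items, and adding worthless ones (Definition~\ref{def:minor}). Submodular, XOS, subadditive, and MPH-$d$ valuations all form such classes. A \emph{$k$-AND} is a valuation on $k$ items that has value $1$ on the full set and at most $1/k$ on every proper subset.

\begin{thm*}[Characterization]
For a minor-closed class $\V$, the following are equivalent.
\begin{enumerate}
\item[(a)] {\sc Matroid-Supply Prophet} with valuations in $\V$ has a constant competitive ratio.
\item[(b)] Auctions with valuations in $\V$ have a constant-ratio prophet inequality.
\item[(c)] They have a constant-ratio prophet inequality from a single sample.
\item[(d)] They have a constant-competitive secretary algorithm.
\item[(e)] For some $k$, the class $\V$ contains no $k$-AND.
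\item[(f)] For some $d$, every valuation in $\V$ is $d$-subadditive.
\end{enumerate}
If $d$ is the least integer satisfying (f), all four ratios lie between $\Omega(d^{1/3})$ and $O(d^4)$.
\end{thm*}

Large ANDs are what is needed to encode the hard instance of \cite{BIK07}. So for minor-closed classes, that instance is the only obstruction to a constant ratio.

\paragraph{Computational efficiency}
As in \cite{CC23}, our results are information-theoretic. Each buyer's bid is drawn from an optimal strategy of a large zero-sum game, and we do not claim a polynomial running time.

\paragraph{Other constraints}
The Main Theorem extends to an intersection of any constant number of matroids per item (Corollary~\ref{cor:inter}). Two natural extensions remain open. One is a single matroid on all buyer--item pairs, in which one buyer may take many elements. The other is the secretary version with arbitrary matroids.

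\subsection{Techniques}

We build on the score-and-mirror framework of Correa and Cristi \cite{CC23}. Every buyer reports a random score for each item she wants, and an item goes to the first buyer who beats the scores of a sampled market. Exchanging the real and sampled markets preserves the distribution, and no item is sold in both scenarios. The \emph{same} exchange works for all items, and this is what allows one to use subadditivity. For a general matroid the argument breaks down, because a buyer can be spanned in both scenarios, or by real and sampled buyers jointly.

Our main new idea is a \emph{dynamic partition into slots}. As buyers arrive, we cut each matroid into rank-one pieces, in a way that treats real and sampled scores identically. The mirror argument then applies inside each piece. The work is in keeping the pieces small. For this we apply the chain decomposition of Feldman, Svensson, and Zenklusen \cite{FSZ16} to an auxiliary polymatroid that detects crowding before it becomes severe. In general the pieces cannot be fixed in advance, since the complete binary matroid has no reduction to a partition matroid with comparably small parts \cite{AKKO23}.

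Scores are chosen by a minimax argument, in the tradition of \cite{FFGL13,DKL20}. The secretary algorithm uses the same scores and one more idea: each buyer computes her request from a \emph{private} random half of the sample. For $d=1$, a constant ratio from a single sample is due to Chawla and Dang \cite{CD26}. We claim no novelty for that case of Theorem~\ref{thm:sec} or of Lemma~\ref{lem:bid}.

Section~\ref{sec:prophet} proves the Main Theorem, Section~\ref{sec:secretary} gives the secretary algorithm, and Section~\ref{sec:char} completes the characterization.

\section{Prophet}\label{sec:prophet}

\begin{defn}[{\sc Matroid-Supply Prophet}]
There are $n$ buyers and $m$ items, and each item $j$ has a matroid $\M_j$ on the ground set $[n]$. Buyer $t$ has a valuation $v_t\sim\mathcal{D}_t$ on subsets of $[m]$, drawn independently. The algorithm knows the matroids and the distributions. At step $t=1,\dots,n$ it observes $v_t$ and irrevocably gives buyer $t$ a bundle. For each $j$, the buyers who hold $j$ must form an independent set of $\M_j$. The goal is to maximize the expected sum of the buyers' values, and $\OPT<\infty$ denotes the expected offline optimum.
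\end{defn}

An ordinary auction is the case in which every $\M_j$ is the uniform matroid of rank one.

\begin{thm}\label{thm:prophet}
For $d$-subadditive buyers, there is a $25d(d+1)^3$-competitive algorithm for {\sc Matroid-Supply Prophet}.
\end{thm}

The Main Theorem is the case $d=1$.

\begin{cor}\label{cor:inter}
If the buyers are subadditive and each item is constrained by an intersection of $k$ matroids, there is a $25k(k+1)^3$-competitive algorithm.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:inter} from Theorem~\ref{thm:prophet}]
Replace each item by $k$ copies, one for each of its matroids. A buyer is given the item only if she receives all $k$ copies. Among $k+1$ disjoint sets of copies, at least one contains no copy of a given item. By subadditivity, the induced valuations on copies are therefore $k$-subadditive.
\end{proof}

We now prove Theorem~\ref{thm:prophet}.

\subsection{A dynamic partition into slots}

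Consider one item, and let $x_t$ be the probability that buyer $t$ requests it. We call $x(X)=\sum_{t\in X}x_t$ the \emph{mass} of $X$. We want to group the buyers into \emph{slots} of small mass, so that serving one buyer per slot is always feasible.

Here is a first attempt. When a buyer who is not yet in a slot makes a request, turn her parallel class into a slot and contract it. This guarantees feasibility. It also identifies all future members of the slot at the moment it is created, so their sampled scores can be looked up in time. But contractions make the rest of the matroid denser. In a uniform matroid, for example, the last slot contains all the remaining buyers.

We therefore act earlier. As soon as part of the matroid becomes twice as dense as it was initially allowed to be, we split it off and raise its \emph{level}. In a part of level $h$, only scores above $h$ may create slots. Each level costs a factor of $4$ in density, and the relevant scores become $4$ times rarer, so the same analysis applies at every level. We will ensure that each buyer moves up a level with probability well below $1/4$. The expected mass of her slot is then bounded. Moreover, no buyer is ever excluded outright: a high enough score always earns her a slot.

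\subsection{Formal description of the algorithm}

\subsubsection*{Notation}

For a matroid $N$ we write $E(N)$ for its ground set and $r_N$ for its rank function. We write $N|X$ and $N/X$ for restriction and contraction, and $X+e$ for $X\cup\{e\}$. A weight vector $y$ with positive entries is \emph{feasible} for $N$ if $y(X)\le r_N(X)$ for all $X\subseteq E(N)$. Set
\[
\epsilon=\frac1{25d},\qquad \gamma=\frac1{10d},\qquad \delta=\frac{\epsilon}{d+1}.
\]

Given $v_t$, draw fresh valuations for the other buyers. Let the \emph{request} $A_t$ be the bundle of $t$ in an optimal allocation for this profile, with ties broken by a fixed rule. Let $x^j_t=\Pr[j\in A_t]$. The pair $(v_t,A_t)$ is distributed like buyer $t$'s valuation and bundle in the offline optimum, so
\begin{equation}\label{eq:lp}
\sum_t\E[v_t(A_t)]=\OPT,\qquad\text{and}\qquad x^j(X)\le r_{\M_j}(X)\quad\text{for all } j \text{ and } X.
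\end{equation}
We delete from $\M_j$ every buyer with $x^j_t=0$. Then $x^j$ is feasible for $\M_j$.

\subsubsection*{Scores}

\begin{lem}\label{lem:bid}
Let $v$ be $d$-subadditive, $A\subseteq[m]$, and $0<\rho<1$. There is a random \emph{score vector} $b\in\mathbb{Z}_{\ge0}^m$, equal to zero outside $A$, with the following properties.
\begin{enumerate}
\item[(i)] $\Pr[b_j>h]\le\rho^h$ for every $j$ and every integer $h\ge0$.
\item[(ii)] Let $p\in\mathbb{Z}_{\ge0}^m$ be any random vector that is independent of $b$ and satisfies $\Pr[p_j\ge h]\le\rho^h/d$ for every $j$ and every integer $h\ge1$. Then
\[
\E\big[v(\{j: b_j>p_j\})\big]\ge \frac{v(A)}{d+1}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal{P}$ be the set of laws allowed for $p$ in (ii). Let $\mathcal{Q}$ be the set of laws of vectors $q\in\mathbb{Z}_{\ge0}^m$ with $\Pr[q_j\ge h]\le\rho^h$ for all $j$ and $h$. Both sets are nonempty and convex. They are closed in $\ell_1$ and have uniformly small tails, so they are compact. For independent $q$ and $p$, the payoff $\E[v(\{j\in A:q_j\ge p_j\})]$ is a continuous bilinear function of their laws. For such a function on compact convex sets, $\max\min=\min\max$ \cite{Sio58}.

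Fix a law in $\mathcal{P}$ and draw $p^0,\dots,p^d$ independently from it. By the union bound, the coordinatewise maximum $q=\max\{p^1,\dots,p^d\}$ has its law in $\mathcal{Q}$. The sets
\[
T_l=\{j: p^l_j>p^k_j\text{ for all }k\ne l\},\qquad l=0,\dots,d,
\]
are disjoint and identically distributed. By \eqref{eq:dsub}, the payoff of $q$ against $p^0$ is $\E[v(A\setminus T_0)]\ge v(A)/(d+1)$.

Hence a single law in $\mathcal{Q}$ achieves this payoff against all of $\mathcal{P}$. Draw $q$ from it, and set $b_j=q_j+1$ for $j\in A$ and $b_j=0$ otherwise.\footnote{The law maximizes, over a compact metric space, a function that is jointly continuous in the law and in $v$. It can therefore be chosen measurably in $v$.}
\end{proof}

A \emph{bid} of buyer $t$ is generated as follows. Take $(v_t,A_t)$ as above. With probability $\delta$ the bid is a score vector for $(v_t,A_t)$ with $\rho=1/4$, and otherwise it is the zero vector. Thus a bid $b$ of buyer $t$ satisfies
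\begin{equation}\label{eq:bidtail}
\Pr[b_j>h]\le\delta\,x^j_t\,4^{-h}\qquad(h\ge0).
\end{equation}

\subsubsection*{A closure that detects crowding}

Let $y$ be feasible for a matroid $N$ with ground set $E$ and rank function $r$. Define
\[
\varphi(X)=2r(X)-y(X),\qquad g(A)=\min_{A\subseteq X\subseteq E}\varphi(X),\qquad \cl{A}=\{e\in E: g(A+e)=g(A)\}.
\]
The function $g$ is monotone. Since $r(X)\le\varphi(X)\le2|X|$, we have $r(A)\le g(A)\le2|A|$. It is also submodular: if $X$ and $Y$ attain $g(A)$ and $g(B)$, then
\[
g(A)+g(B)\ge\varphi(X\cup Y)+\varphi(X\cap Y)\ge g(A\cup B)+g(A\cap B).
\]
As for any monotone submodular function, it follows that $A\subseteq\cl{A}$, that $g(\cl{A})=g(A)$, and that the map $A\mapsto\cl{A}$ is monotone and idempotent.

Call $F$ \emph{closed} if $F=\cl{F}$. Suppose $F$ is closed and $e\in X\subseteq E\setminus F$. Then $\varphi(F\cup X)\ge g(F+e)>g(F)$. So the minimum defining $g(F)$ is attained only at $F$, which gives
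\begin{equation}\label{eq:closed}
y(X)<2\,r_{N/F}(X)\qquad\text{for every nonempty }X\subseteq E\setminus F.
\end{equation}
In particular $N/F$ has no loops, so every closed set is a flat of $N$.

The next lemma adapts the decomposition step of \cite{FSZ16} to this closure.

\begin{lem}\label{lem:split}
Let $y$ be feasible for $N$, with $E\neq\emptyset$. Let $R$ contain each $e\in E$ independently with probability $\epsilon y_e$. There is a closed set $F\ne E$ such that
\[
\Pr\big[e\in\cl{F\cup R}\big]\le\gamma\qquad\text{for every }e\in E\setminus F.
\]
\end{lem}

\begin{proof}
Let $F$ minimize $\Psi(F)=\E[g(F\cup R)]-(1-\gamma)g(F)$. Since $F\cup R\subseteq\cl{F}\cup R\subseteq\cl{F\cup R}$, replacing $F$ by $\cl{F}$ does not change $\Psi$. So we may assume that $F$ is closed. We have $F\ne E$ because
\[
\Psi(\emptyset)\le2\,\E|R|\le2\epsilon\,r(E)<\gamma\,r(E)\le\gamma\,g(E)=\Psi(E).
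\]
Fix $e\notin F$ and let $\Delta=g(F+e)-g(F)>0$. From $\Psi(F+e)\ge\Psi(F)$ and submodularity,
\[
(1-\gamma)\Delta\le\E\big[g((F\cup R)+e)-g(F\cup R)\big]\le\Delta\cdot\Pr\big[e\notin\cl{F\cup R}\big].\qedhere
\]
\end{proof}

\subsubsection*{Slots}

The \emph{slot process} (Algorithm~\ref{alg:slots}) takes a matroid $\M$, a feasible vector $x$, and an online sequence of nonnegative integers $s_t$. It maintains a collection of slots and cells.

A \emph{cell} is a triple $(N,h,F)$. Here $N$ is a minor of $\M$ for which $4^{-h}x$ is feasible, and $F\subseteq E(N)$ is closed. Closures in this cell always refer to the pair $(N,4^{-h}x)$. The cell has \emph{level} $h$, its \emph{members} are $E(N)\setminus F$, and its \emph{matroid} is $N/F$. During the life of a cell only $F$ changes.

\begin{algorithm}[H]
\caption{Slots}\label{alg:slots}
\medskip
Procedure {\sc Open}$(N,h)$, which does nothing if $E(N)=\emptyset$:
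\begin{enumerate}
\item Let $F$ be given by Lemma~\ref{lem:split} for $(N,4^{-h}x)$, and create the cell $(N,h,F)$.
\item Call {\sc Open}$(N|F,h)$.
\end{enumerate}
Initially, call {\sc Open}$(\M,0)$. At step $t$, if $t$ is a member of a cell $(N,h,F)$ and $s_t>h$:
\begin{enumerate}
\item Let $P\leftarrow\spn_N(F+t)$ and $F'\leftarrow\cl{F+t}$.
\item Create the slot $\{u\in P\setminus F: u\ge t\}$.
\item Call {\sc Open}$\big((N|F')/P,\ h+1\big)$.
\item Update the cell to $(N,h,F')$.
\end{enumerate}
\end{algorithm}

We check that the process is well defined. The recursion in {\sc Open} ends because $F\ne E(N)$, and feasibility is preserved under restriction. In a step we have $P\subseteq F'$, because $F'$ is a flat. The matroid $N'=(N|F')/P$ has no loops, because $P$ is a flat. So by \eqref{eq:closed}, every nonempty $X\subseteq F'\setminus P$ satisfies
\[
4^{-h}x(X)<2\,r_{N/F}(X)\le2\big(r_{N'}(X)+1\big)\le4\,r_{N'}(X).
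\]
Hence $4^{-(h+1)}x$ is feasible for $N'$, as required. At all times the slots and the member sets of the cells are pairwise disjoint. Together they contain every element whose step has not yet occurred.

\subsubsection*{Algorithm}

\begin{algorithm}[H]
\caption{Prophet}\label{alg:prophet}
\begin{enumerate}
\item For each buyer $u$, draw independent \emph{sample bids} $b^1_u,\dots,b^d_u$, using fresh valuations from $\mathcal{D}_u$.
\item For each item $j$, start a slot process on $(\M_j,x^j)$.
\item When buyer $t$ arrives, draw her \emph{real bid} $b^0_t$ using her true valuation $v_t$. For each item $j$ with $x^j_t>0$:
\begin{enumerate}
\item Run step $t$ of the slot process of $j$, with $s_t=\max_{0\le l\le d}b^l_{tj}$.
\item Give $j$ to $t$ if $t$ lies in a slot $\Sigma$ of this process, no earlier buyer in $\Sigma$ has received $j$, and $b^0_{tj}>b^l_{uj}$ for all $u\in\Sigma$ and all $l\ge1$.
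\end{enumerate}
\end{enumerate}
\end{algorithm}

\subsection{Analysis}

\subsubsection*{Main lemma}

Consider one slot process and an element $t$. Let $\ell_t$ be the largest level of a cell of which $t$ is a member before step $t$. While $t$ is a member of a cell $(N,h,F)$, its \emph{class} is $\spn_N(F+t)\setminus F$. Once $t$ is in a slot, its class is that slot.

Call $u$ a \emph{rival} of $t$ if $u$ lies in the class of $t$ just before step $\min\{u,t\}$. Let $C_t$ be the set of rivals of $t$; it includes $t$. Both $\ell_t$ and $C_t$ are determined by the inputs before step $t$. The event $u\in C_t$ is also determined by the inputs before step $u$.

\begin{lem}\label{lem:main}
The slot process has the following properties.
\begin{enumerate}
\item[(i)] Any set formed by taking at most one element from each slot is independent in $\M$.
\item[(ii)] If $s_t>\ell_t$, then after step $t$ the element $t$ lies in a slot, and this slot is contained in $C_t$.
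\item[(iii)] Suppose the $s_u$ are independent, with $\Pr[s_u>h]\le\epsilon\,x_u4^{-h}$ for all $u$ and all $h\ge0$. Then for every $t$ and every $h\ge0$,
\[
\Pr[\ell_t\ge h]\le\gamma^h\qquad\text{and}\qquad\E[x(C_t)]\le\frac{2}{1-4\gamma}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) We use the following fact: the union of an independent set of $N|X$ and an independent set of $N/X$ is independent in $N$. Choose an independent set in the matroid of every cell, and at most one element from every slot. We claim that at all times the union is independent in $\M$.

A call to {\sc Open} replaces $N$ by $N/F$ and $N|F$. A step replaces $N/F$ by the three minors $(N|P)/F$, $(N|F')/P$, and $N/F'$. The first of these has no loops and contains the new slot. By the fact above, both operations preserve the claim.

(ii) If $t$ is not already in a slot before step $t$, it is a member of a cell of level $\ell_t$, and so it creates a slot that contains it. In either case, let $\Sigma$ be the slot of $t$, created at step $f\le t$ in a cell $(N,h,F)$. Since $t\in\spn_N(F+f)\setminus F$ and $F$ is a flat, we have $\spn_N(F+t)=\spn_N(F+f)$. So the class of $t$ contains $\Sigma$ from just before step $f$ onward. Every $u\in\Sigma$ has $\min\{u,t\}\ge f$, and is therefore a rival of $t$.

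(iii) Before step $t$, the element $t$ passes through exactly one cell of each level $0,1,\dots,\ell_t$. Condition on the history up to the moment it enters its level-$k$ cell $(N,k,F_0)$, which is the moment that cell is created. Let $R'$ be the set of $u\in E(N)$ whose steps are still to come and for which $s_u>k$.

Every later update of this cell has the form $F\leftarrow\cl{F+u}$ with $u\in R'$. By induction, $F\subseteq\cl{F_0\cup R'}$ at all times. So $t$ can leave the cell only if $t\in\cl{F_0\cup R'}$. Given the history, $R'$ contains each $u$ independently with probability at most $\epsilon4^{-k}x_u$. By Lemma~\ref{lem:split} and monotonicity of the closure, $t$ leaves with probability at most $\gamma$. Hence $\Pr[\ell_t\ge k+1]\le\gamma\Pr[\ell_t\ge k]$, which proves the first bound.

While $t$ stays in one cell, its class only grows. Indeed, let $u\in\spn_N(F+t)\setminus F$, and suppose $F$ grows to a flat $F'$ that does not contain $t$. Then $u\in\spn_N(F'+t)$. Also $u\notin F'$, since otherwise $t\in\spn_N(F+u)\subseteq F'$.

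A class has rank one in the matroid of its cell, so at level $k$ its mass is less than $2\cdot4^k$ by \eqref{eq:closed}. If $t$ enters a slot, that slot is contained in its previous class. Thus $x(C_t)\le\sum_{k=0}^{\ell_t}2\cdot4^k$, and
\[
\E[x(C_t)]\le\sum_{k\ge0}2\cdot4^k\gamma^k=\frac2{1-4\gamma}.\qedhere
\]
\end{proof}

\subsubsection*{Putting it all together}

Fix a buyer $t$. For an item $j$ with $x^j_t>0$, let $\ell^j_t$ and $C^j_t$ be her level and her set of rivals in the slot process of $j$. Define her \emph{threshold} to be
\[
p_{tj}=\max\Big(\{\ell^j_t\}\cup\big\{b^l_{uj}: u\in C^j_t,\ 0\le l\le d,\ (u,l)\ne(t,0)\big\}\Big).
\]
If $x^j_t=0$, set $p_{tj}=0$; almost surely she does not bid on such an item. Let $W_t=\{j: b^0_{tj}>p_{tj}\}$, and let $S_t$ be the bundle that she actually receives.

\begin{lem}\label{lem:win}
$\E[v_t(W_t)]\ge\frac{\delta}{d+1}\E[v_t(A_t)]$.
\end{lem}

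\begin{proof}
Fix $j$ with $x^j_t>0$. The inputs to its slot process are independent. By \eqref{eq:bidtail} and $(d+1)\delta=\epsilon$, they satisfy the hypothesis of Lemma~\ref{lem:main}(iii). The event $u\in C^j_t$ is independent of the bids of $u$. So for $h\ge1$,
\begin{align*}
\Pr[p_{tj}\ge h]&\le\Pr[\ell^j_t\ge h]+\sum_u\Pr[u\in C^j_t]\cdot\epsilon\,x^j_u\,4^{-(h-1)}\\
&\le\Big(4\gamma+\frac{8\epsilon}{1-4\gamma}\Big)4^{-h}
\le\Big(\frac{2}{5d}+\frac{8}{15d}\Big)4^{-h}\le\frac{4^{-h}}{d}.
\end{align*}
The vector $p_t$ is a function of the bids other than $b^0_t$, so it is independent of all the randomness used to generate $b^0_t$. Condition on $(v_t,A_t)$ and on the event, of probability $\delta$, that $b^0_t$ is a score vector. Then apply Lemma~\ref{lem:bid}(ii).
\end{proof}

The last step is the mirror argument of \cite{CC23}, carried out inside the slots.

\begin{lem}\label{lem:mirror}
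$\E[v_t(S_t)]\ge\frac1{d+1}\E[v_t(W_t)]$.
\end{lem}

\begin{proof}
The allocation is a function of the bids. For $l=0,\dots,d$, define \emph{scenario $l$} by exchanging $b^0_u$ and $b^l_u$ for every $u<t$. Let $S^l_t$ be the bundle of $t$ in scenario $l$. The $d+1$ bids of each buyer are i.i.d., so $(v_t,S^l_t)$ has the same distribution as $(v_t,S_t)$. The exchange does not change the input of any slot process. Hence the slots, the thresholds $p_t$, and the set $W_t$ are the same in all scenarios.

Let $T_l=W_t\setminus S^l_t$. We claim that these sets are disjoint. Fix $j\in W_t$. By Lemma~\ref{lem:main}(ii), $t$ lies in a slot $\Sigma\subseteq C^j_t$. In every scenario, $b^0_{tj}$ exceeds all sample scores for $j$ in $\Sigma$. So $j\in T_l$ only if, in scenario $l$, an earlier buyer in $\Sigma$ received $j$. In terms of the original bids, this requires
\[
\max_{u\in\Sigma,\ u<t}b^l_{uj}\ >\ \max_{u\in\Sigma,\ u<t}b^k_{uj}\qquad\text{for all }k\ne l.
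\]
This holds for at most one $l$, which proves the claim. By \eqref{eq:dsub} and monotonicity,
\[
v_t(W_t)\le\sum_{l=0}^d v_t(W_t\setminus T_l)\le\sum_{l=0}^d v_t(S^l_t).
\]
Taking expectations completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prophet}]
Each item goes only to buyers in its slots, and to at most one buyer per slot. So the allocation is feasible by Lemma~\ref{lem:main}(i). By Lemmas~\ref{lem:win} and~\ref{lem:mirror} and by \eqref{eq:lp},
\[
\sum_t\E[v_t(S_t)]\ge\frac{\delta}{(d+1)^2}\,\OPT=\frac{\OPT}{25d(d+1)^3}.\qedhere
\]
\end{proof}

\begin{rem}
The only property of the requests that we used is \eqref{eq:lp}. The guarantee therefore holds against the ex-ante relaxation, in which the rank constraints need only hold in expectation. Also, the algorithm only needs to know which buyers have already arrived. So the order may be unknown, as long as it is fixed independently of the valuations and of the algorithm's coins.
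\end{rem}

\section{Secretary}\label{sec:secretary}

We now turn to ordinary auctions with no distributional information.

\begin{defn}[{\sc Auction Secretary}]
An adversary chooses valuations $v_1,\dots,v_n$ on $m$ items. The algorithm knows only $n$ and $m$, and the buyers arrive in a uniformly random order. Each buyer reveals her valuation and irrevocably receives a bundle of unsold items. The goal is to maximize the expected sum of values, and $\OPT$ denotes the offline optimum.
\end{defn}

\begin{thm}\label{thm:sec}
For $d$-subadditive buyers, there is a $(5d+1)(d+1)^3$-competitive algorithm for {\sc Auction Secretary}. The same ratio is achievable for auctions in the prophet model, given one sample from each distribution.
\end{thm}

\subsection{Secretary algorithm}

To use Lemma~\ref{lem:bid}, we need every item to be lightly requested by the other buyers, \emph{conditioned on} the request of the current buyer. If all requests are computed from one common sample, this can fail. The sample may be unrepresentative for some items, and a buyer's request may reveal which ones. We therefore let each buyer see only her own random half of the sample. From her point of view, every competitor is then hidden among many buyers she has not seen.

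\paragraph{Notation}
For every set $Z$ of buyers, fix an optimal allocation $(O_u(Z))_{u\in Z}$ of all the items to $Z$. Ties are broken using the buyers' names, which we may assign at random, and never using their arrival times. Let
\[
a=\frac{5d}{5d+1},\qquad\beta=\frac{1-a}{d+1},\qquad\rho=\frac45 .
\]
A maximum over an empty set is $0$.

\begin{algorithm}[H]
\caption{Secretary}\label{alg:sec}
\begin{enumerate}
\item Independently, put each buyer in the \emph{pool} with probability $a$, and in each of the groups $G_0,\dots,G_d$ with probability $\beta$. Buyers outside $G_0$ are observed first and receive nothing.
\item Each buyer $u$ outside the pool is a \emph{bidder}. She draws her own uniformly random subset $Q_u$ of the pool, requests $A_u=O_u(Q_u+u)$, and draws a score vector $b_u$ for $(v_u,A_u)$ with parameter $\rho$.
\item A buyer $t\in G_0$ receives every unsold item $j$ with $b_{tj}>\max\{b_{uj}:u\in G_1\cup\dots\cup G_d\}$.
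\end{enumerate}
\end{algorithm}

To implement the first line, draw $n$ independent roles and sort them so that those for $G_0$ come last. Give the $i$-th role to the $i$-th arrival. Since the order is uniformly random, the roles of the buyers are independent with the stated probabilities.

\subsection{Analysis}

\begin{lem}\label{lem:private}
Condition on $t\in G_0$ and $Q_t=Q$. For every item $j$, the expected number of bidders $u\ne t$ with $j\in A_u$ is at most $\rho/d$.
\end{lem}

\begin{proof}
All probabilities are conditional. The buyers in $Q$ are in the pool. The buyers in $U=[n]\setminus(Q+t)$ still have independent roles. Each is in the pool with probability $\frac{a/2}{1-a/2}$, and is a bidder with probability $\kappa=\frac{1-a}{1-a/2}$.

Let $Z$ be a random set that contains, independently, each buyer of $Q$ with probability $1/2$ and each buyer of $U$ with probability $\sigma=\frac{a/4}{1-a/2}$. Given that $u\in U$ is a bidder, $Q_u+u$ is distributed like $Z$ given $u\in Z$. Therefore
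\[
\sum_{u\in U}\Pr[u\text{ is a bidder and }j\in A_u]
=\frac{\kappa}{\sigma}\sum_{u\in U}\Pr[u\in Z\text{ and }j\in O_u(Z)]\le\frac\kappa\sigma,
\]
since $O(Z)$ gives $j$ to at most one buyer. Finally, $\kappa/\sigma=4(1-a)/a=\rho/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sec}]
Fix $t$ and condition on $t\in G_0$. Let $p_j$ be the largest score for $j$ among the other bidders, and let $W_t=\{j:b_{tj}>p_j\}$. Given $Q_t$, the request $A_t$ is fixed and $b_t$ is independent of $p$. By Lemmas~\ref{lem:private} and~\ref{lem:bid}(i),
\[
\Pr[p_j\ge h\mid Q_t]\le\frac{\rho}{d}\cdot\rho^{h-1}\qquad(h\ge1).
\]
So Lemma~\ref{lem:bid}(ii) gives $\E[v_t(W_t)]\ge\E[v_t(A_t)]/(d+1)$.

Let $T_l$ be the set of items for which the largest score in $G_l\setminus\{t\}$ strictly exceeds the largest score in every other $G_k\setminus\{t\}$. These sets are disjoint. No other buyer can take an item outside $T_0$. So $t$ receives all of $W_t\setminus T_0$, whatever the order within $G_0$.

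Given the pool and all the scores, $W_t$ is fixed, and the other bidders are assigned to groups independently and uniformly. So $T_0,\dots,T_d$ are identically distributed. By \eqref{eq:dsub}, the expected value of buyer $t$ is at least $\E[v_t(W_t)]/(d+1)$.

It remains to sum over $t$. Let $Y$ contain each buyer independently with probability $a/2$. Given $t\in G_0$, the set $Q_t+t$ is distributed like $Y$ given $t\in Y$. Hence
\[
\sum_t\E[v_t(A_t)\mid t\in G_0]=\frac2a\,\E\Big[\sum_{t\in Y}v_t(O_t(Y))\Big]\ge\OPT,
\]
where the inequality compares $O(Y)$ with the global optimum restricted to $Y$. The expected welfare is therefore at least
\[
\frac{\beta}{(d+1)^2}\,\OPT=\frac{\OPT}{(5d+1)(d+1)^3}.
\]

For the single-sample claim we use the reduction of Azar, Kleinberg, and Weinberg \cite{AKW14}. Draw the roles in advance. Run the algorithm with sampled valuations for the buyers outside $G_0$, and with true valuations for the buyers in $G_0$. This mixed profile is independent of the roles and has the same distribution as the true profile. The analysis above holds for any order within $G_0$.
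\end{proof}

\section{Valuations that admit a constant ratio}\label{sec:char}

\begin{defn}\label{def:minor}
Let $v$ be a valuation, let $(B_i)_{i\in I}$ be finitely many pairwise disjoint (possibly empty) sets of items, and let $c\ge0$. The valuation $S\mapsto c\cdot v(\bigcup_{i\in S}B_i)$ on the item set $I$ is a \emph{minor} of $v$. A class of valuations is \emph{minor-closed} if it contains all minors of its members.
\end{defn}

\begin{lem}\label{lem:and}
A valuation that is not $(2k-1)$-subadditive has a $k$-AND as a minor. Conversely, a $k$-AND is not $d$-subadditive for any $d\le k-2$.
\end{lem}

\begin{proof}
Suppose that $A$ and $T_0,\dots,T_{2k-1}$ violate \eqref{eq:dsub}. We may assume that each $T_l\subseteq A$ and, after scaling, that $v(A)=1$. The $2k$ values $v(A\setminus T_l)$ sum to less than $1$, so at least $k$ of them are below $1/k$. Use $k$ such sets $T_l$ as bundles, and add the rest of $A$ to the first bundle. All the bundles together are worth $1$. By monotonicity, every proper subfamily is worth less than $1/k$.

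For the converse, let $A$ be the full set and let $T_0,\dots,T_d$ be distinct singletons. The right side of \eqref{eq:dsub} is then at most $(d+1)/k<1$.
\end{proof}

The next proof uses the instance of \cite{BIK07}, encoded by lines over a finite field in the manner of \cite{KW12}.

\begin{thm}\label{thm:lower}
Let $q$ be a prime, and let $\V$ be a minor-closed class that contains a $q^3$-AND. Then auctions with valuations in $\V$ have competitive ratio at least $q/5$ in the prophet, single-sample, and secretary models.
\end{thm}

\begin{proof}
The items are the $q^3$ triples in $[q]\times\mathbb{F}_q\times\mathbb{F}_q$. The buyers are the pairs $(z,y)\in\mathbb{F}_q^{\,q}\times\mathbb{F}_q$, and buyers with the same $z$ form a \emph{team}. Buyer $(z,y)$ wants the $q^2$ items
\[
B_{z,y}=\{(i,w,\,wz_i+y): i\in[q],\ w\in\mathbb{F}_q\}.
\]
Teammates want disjoint bundles. Buyers in different teams want intersecting bundles, because $wz_i+y=wz'_i+y'$ has a solution $w$ whenever $z_i\ne z'_i$.

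By bundling the items of the $q^3$-AND, we find in $\V$ a valuation that depends only on the items of $B_{z,y}$, is $1$ on the whole bundle, and is at most $q^{-3}$ on its proper subsets. Independently with probability $1/q$, each buyer is \emph{active} and has this valuation. Otherwise she has the zero valuation, which is also in $\V$.

There are $q^q$ teams, and each is fully active with probability $q^{-q}$. So the expected optimum is at least $(1-1/e)q$.

Now consider an online algorithm, with any order that is independent of the valuations. Once an active buyer receives her whole bundle, only her teammates can receive theirs. In expectation, fewer than one of her later teammates is active. So complete bundles contribute at most $2$ in expectation. At most $q^3$ buyers receive any item, so incomplete bundles contribute at most $1$. The ratio is thus at least $(1-1/e)q/3\ge q/5$.

This bound holds when the distributions are known, and hence also with a single sample. Taking a uniformly random order and averaging over the valuations gives the secretary bound.
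\end{proof}

\begin{proof}[Proof of the Characterization]
Lemma~\ref{lem:and} shows that (e) and (f) are equivalent. By Theorems~\ref{thm:prophet} and~\ref{thm:sec}, (f) implies (a)--(d), with ratio $O(d^4)$.

Conversely, suppose that some valuation in $\V$ is not $(2q^3-1)$-subadditive, where $q$ is prime. By Lemma~\ref{lem:and} and Theorem~\ref{thm:lower}, the ratios in (b)--(d) are at least $q/5$. So is the ratio in (a), since auctions are a special case. If (f) fails, this applies to every prime, and so (a)--(d) all fail. If $d$ is the least integer satisfying (f), it applies to every prime with $2q^3\le d$, and Bertrand's postulate gives the bound $\Omega(d^{1/3})$.
\end{proof}

\end{document}
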